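\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ff}{\mathbb F}
\newcommand{\cat}{\mathsf C}
\newcommand{\D}{\mathsf D}
\newcommand{\A}{\mathsf A}
\newcommand{\Fr}{\mathsf F}
\newcommand{\vect}{\mathsf{Vec}}
\newcommand{\cP}{\mathcal P}
\newcommand{\Bim}{\mathsf{Bim}_{\mathsf{fgp}}^{\mathsf{tr}}}
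\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}

\title{Classifying free realizations of rigid C*-tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cat$ be a countably generated rigid C*-tensor category. To every weighted two-term complex of free modules over its fusion ring we attach a realization of $\cat$ by bimodules over a simple, exact, separable, unital C*-algebra with unique trace. We prove that the homotopy type of the complex is a complete invariant of the realization. No amenability is assumed. The GJS realization of Hartglass and Hern\'andez Palomares belongs to this class, and does not depend on the generating object $\sigma\oplus\overline\sigma$. As an application, $\cat$ is realized by trace-compatible bimodules over $C^*_r(F_\infty)$ if and only if all of its dimensions are integers.
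\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Popa's reconstruction theorem \cite{Po95} uses amalgamated free products to produce a subfactor from a standard invariant. Popa and Shlyakhtenko \cite{PS03} showed that both factors can be taken to be $L(F_\infty)$. Building on the diagrammatic construction of Guionnet, Jones and Shlyakhtenko (GJS) \cite{GJS10}, Brothier, Hartglass and Penneys \cite{BHP12} realized every countably generated rigid C*-tensor category (RC*TC) over this one factor. Hartglass and Hern\'andez Palomares obtained the following C*-algebraic version.

\begin{theorem*}[\cite{HHP20}]
Every countably generated RC*TC $\cat$ admits a fully faithful bi-involutive strong monoidal functor $\cat\hookrightarrow\Bim(B_0)$, where $B_0$ is a unital, simple, separable, exact GJS C*-algebra with unique trace. The group $K_0(B_0)$ is free abelian on the simple objects of $\cat$.
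\end{theorem*}

Here $\Bim(B)$ is the category of finitely generated projective Hilbert bimodules compatible with the trace. We call such a functor a \textbf{realization} of $\cat$ over $B$. The algebra $B_0$ changes with $\cat$, and the functor is built from a choice of generating object. Some dependence on $\cat$ is unavoidable: as observed in \cite{HHP20}, the dimensions of $\cat$ must lie in the countable group $\tr(K_0(B))$. This leaves an existence problem and a uniqueness problem.

\begin{question}
Is this the only obstruction to a C*-algebraic form of the universality of $L(F_\infty)$? Which categories are realized over $C^*_r(F_\infty)$? When are two realizations built from free products the same?
\end{question}

We answer these questions by classifying a class of realizations. Let $R$ be the fusion ring of $\cat$ and $d$ its dimension function. A \textbf{weighted complex} consists of
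\begin{itemize}
\item a map $\partial:M_1\to M_0$ of countably generated free right $R$-modules, with kernel $H_1$ and cokernel $H_0$;
\item an additive map $\mu:H_0\to\R$ with $\mu(\xi c)=\mu(\xi)d(c)$;
\item a base point in $H_0$ at which $\mu$ takes the value $1$.
\end{itemize}
Homotopy equivalences are required to preserve $\mu$ and the base point. A \textbf{free realization} (Definition \ref{dfn::free}) is given by generating objects and freely adjoined isomorphisms between sums of their translates. These generators and relations form a weighted complex.

\begin{theoremalpha}\label{thm::A}
Let $\cat$ be a countably generated RC*TC.
\begin{enumerate}
\item Every free realization of $\cat$ is a realization over a unital, simple, separable, exact C*-algebra $B$ with unique trace and stable rank one. The $R$-modules $K_0(B)$ and $K_1(B)$ are the homology modules of its complex.
\item Two free realizations are equivalent if and only if their weighted complexes are homotopy equivalent.
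\item Every weighted complex occurs, up to homotopy equivalence.
\end{enumerate}
\end{theoremalpha}

In particular, every countable $R$-module with a weight and a base point is the $K_0$-module of a realization. The GJS realization turns out to be the simplest member of the class.

\begin{theoremalpha}\label{thm::B}
Let $(\sigma_i)$ be a nonempty, finite or countable family of nonzero objects generating $\cat$. The GJS realization built from the objects $\sigma_i\oplus\overline{\sigma_i}$ is equivalent to the free realization with complex $0\to R$, weight $d$ and base point $1$. Hence it does not depend on the family $(\sigma_i)$.
\end{theoremalpha}

Comparing the classification for $\cat$ with the one for $\vect$ solves the existence problem.

\begin{theoremalpha}\label{thm::C}
Let $\Lambda\subset\R$ be a countable subgroup containing $1$. There is a unital, simple, separable, exact C*-algebra $B_\Lambda$, whose unique trace identifies $K_0(B_\Lambda)$ with $\Lambda$, such that the following are equivalent for every countably generated RC*TC $\cat$:
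\begin{enumerate}
\item $\cat$ is realized over $B_\Lambda$;
\item $\cat$ is realized over some unital simple C*-algebra $B$ with unique trace and $\tr(K_0(B))=\Lambda$;
\item $d(c)\Lambda\subset\Lambda$ for all $c\in\cat$.
\end{enumerate}
One can take $B_\Z=C^*_r(F_\infty)$. Thus $\cat$ is realized over $C^*_r(F_\infty)$ exactly when its dimensions are integers.
\end{theoremalpha}

For $\cat=\vect$ there is no action to keep track of, and our results overlap with recent work on the algebras themselves. Hirshberg and Phillips \cite{HiPh26} proved absorption theorems for infinite reduced free products. OpenAI \cite{OAI26} proved that the free group factors are isomorphic. Shlyakhtenko \cite{Sh26} adapted that argument to show that the C*-algebras of $n\geq2$ free semicircular elements are isomorphic, and obtained absorption results for $C^*_r(F_n)$. Elliott, Li and Niu \cite{ELN26} classify certain reduced free products of nuclear C*-algebras. Theorems \ref{thm::A} and \ref{thm::B} are equivariant with respect to an arbitrary category, which may for instance have property (T). On the existence side, the closest work is that of Kitamura \cite{Ki24}, who showed that every countable RC*TC acts outerly on $\mathcal O_2$ and studied which $R$-modules arise from Kirchberg algebras; see also \cite{Ki26}. Kirchberg algebras have no trace, so the obstruction above does not arise for them.

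The proof has four steps.

$\clubsuit$ In Section \ref{sec::generators} we regard a realization as a module category with a trace, and enlarge it by orbits of free generators. The equivariant free product goes back to \cite{Po95,Ya99}. Freely adjoining an isomorphism between two projective modules is an idea of Bergman \cite{Be74}.

$\clubsuit\clubsuit$ In Section \ref{sec::classifying} we show that, in the presence of infinitely many semicircular generators, Tietze transformations do not change the module category. A swindle reduces homotopy equivalences to these transformations, and relative K-theory recovers the complex.

$\clubsuit\clubsuit\clubsuit$ In Section \ref{sec::absorbing} we show that one orbit of generators can absorb infinitely many more. We use the method of \cite{OAI26}: a small cocycle with a prescribed value on a long word drives a trace-preserving flow. Our flows only multiply or conjugate generators by unitaries, and they commute with the action of $\cat$. The proof is given in full.

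$\clubsuit\clubsuit\clubsuit\clubsuit$ In Section \ref{sec::realizing} we forget the action to obtain Theorem \ref{thm::C}. We also show that every free realization yields the functor of \cite{BHP12} on passing to von Neumann algebras.

\section{Background}

\subsection{Rigid C*-tensor categories and their realizations}

Throughout, $\cat$ is a strict RC*TC with simple unit and a countable set $\Irr$ of representatives of its simple objects, including the unit. We use balanced duals and often omit the symbol $\otimes$ between objects. All categories are completed under direct sums and subobjects.

Let $B$ be a unital simple C*-algebra with unique tracial state $\tr$. As in \cite{HHP20}, the objects of $\Bim(B)$ are the normalized, minimal Hilbert $B$-bimodules that have finite left and right bases and satisfy $\tr\langle\eta|\xi\rangle_B=\tr{}_B\langle\xi,\eta\rangle$. The dimension of such a bimodule is $\sum_i{}_B\langle\xi_i,\xi_i\rangle$, for any right basis $(\xi_i)$. Two realizations are \textbf{equivalent} if some isomorphism of the underlying algebras carries one to the other, up to a monoidal unitary natural isomorphism.

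\subsection{Tracial modules}

A \textbf{tracial category} is a C*-category $\D$ with faithful positive functionals $\Tr$ on its endomorphism algebras, such that $\Tr(fg)=\Tr(gf)$. The \textbf{weight} of an object $a$ is $\Tr(a):=\Tr(1_a)$. We write $\tr$ for the normalized trace on $\End(a)$, and call elements of its kernel \textbf{centered}. Since
$$\|f\|=\lim_n\Tr\big((f^*f)^n\big)^{1/2n},$$
a substitution of generators that preserves the traces of all words, up to a fixed positive factor, extends to an isometric $*$-functor. Taking weak closures gives the \textbf{W*-completion} of $\D$.

A \textbf{tracial module} is a tracial category with a strict right action of $\cat$ by $*$-functors, such that
\begin{equation}\label{eqn::module}
\Tr(f)=\Tr(\ptr_cf)\qquad\text{for }f\in\End(ac).
\end{equation}
Here $\ptr_cf=(1_a\otimes\mathrm{coev}_c^*)(f\otimes\overline c)(1_a\otimes\mathrm{coev}_c)$, and $f\otimes c$ stands for $f\otimes1_c$. In particular $\Tr(f\otimes c)=d(c)\Tr(f)$, so the W*-completion is again a tracial module. The \textbf{regular module} is $\cat$ itself, with a positive multiple of its categorical trace.

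Our modules have a distinguished object $m$ of weight $1$. We call $\D$ \textbf{connected} if each of its objects embeds into some $m^{\oplus n}$. An isomorphism \textbf{over} a submodule $\D_0$ is a trace-preserving equivalence of modules that is the identity on $\D_0$.

\subsection{Reduced free products}

All free products are reduced and are taken with respect to faithful traces or the associated conditional expectations.

For a $*$-functor $\A\to\D$ whose image contains every object of $\D$ as a subobject, let $K_*(\A,\D)$ denote relative K-theory. The group $K_0(\A,\D)$ is generated by triples $[P,Q,U]$, where $P,Q\in\A$ and $U$ is a unitary between their images. There is an exact sequence \cite[Chapter II]{Ka78}
\begin{equation}\label{eqn::relative}
K_1(\A)\to K_1(\D)\to K_0(\A,\D)\to K_0(\A)\to K_0(\D)\to K_1(\A,\D),
\end{equation}
in which $[P,Q,U]\mapsto[P]-[Q]$. For inclusions of C*-algebras these are the K-groups of the mapping cone. We use the following known results.

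\begin{itemize}
\item[(F1)] The free product of two unital tracial C*-algebras, each containing a Haar unitary, is simple and has a unique trace \cite{Av82}. It has stable rank one \cite{DHR97}, and hence cancellation of projections.
\item[(F2)] Amalgamated free products of exact C*-algebras are exact \cite{Dy04}.
\item[(F3)] For separable unital C*-algebras, the natural map $K_*(D,A_2)\to K_*(A_1,A_1*_DA_2)$ is an isomorphism. This is the excision form of the Mayer--Vietoris theorem of \cite{FG20}.
\item[(F4)] The law of an operator-valued semicircular family is determined by its covariance. A standard semicircular element free from $(D,\tr)$ is the same thing as a $D$-valued semicircular element with covariance $f\mapsto\tr(f)1$ \cite{Sh99}.
\item[(F5)] Let $s$ be such an element, let $p\in D$ be a projection with $0<\tr(p)\leq\frac12$, and put $X=(1-p)sp$. Then $X^*X$, in the corner of $p$, has an atomless free Poisson law whose support is an interval. It is invertible there if $\tr(p)<\frac12$. See \cite[Section 2]{Ha15}.
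\end{itemize}

\section{Free generators}\label{sec::generators}

\subsection{Enlarging a tracial category}

Let $\D$ be a tracial category, let $a_i$ be nonzero objects, and let $E_i$ be unital C*-algebras with faithful tracial states. Think of $E_i$ as an algebra of new endomorphisms of $a_i$. A \textbf{reduced word} is a composable product
$$f_0e_1f_1\cdots e_nf_n,\qquad n\geq1,$$
where the $f_k$ are morphisms of $\D$, each $e_k\in E_{i_k}$ is centered, and $f_k$ is centered whenever $0<k<n$ and $i_k=i_{k+1}$. The \textbf{free extension} is the tracial category generated by $\D$ and the $E_i$ in which all reduced words that are endomorphisms have trace zero. It has a trace-preserving expectation $\E$ onto $\D$ that kills reduced words.

For a single algebra $E$ at $a$, the condition says that $E$ is free from $\End_\D(a)$. The extension is then constructed from the algebras
\begin{equation}\label{eqn::amalgam}
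\End_\D(a\oplus r)*_{\C^2}(E\oplus\C),\qquad r\in\D.
\end{equation}
Several algebras can be adjoined one at a time, in any order.

Let $X$ be a morphism between objects of $\D$ in a larger tracial category. Its \textbf{law} over $\D$ is the list of traces of words in $X$, $X^*$ and morphisms of $\D$. We write $\D[X]$ for the category they generate.

\begin{definition}
We consider three \textbf{types} of morphisms over $\D$.
\begin{itemize}
\item A \textbf{loop} at $a$ is a standard semicircular endomorphism of $a$ that is free from $\End_\D(a)$.
\item A \textbf{Gaussian} $a\to b$ has the law of the corner $a\to b$ of a loop at $a\oplus b$.
\item A \textbf{Haar isometry} $a\to b$, where $\Tr(a)\leq\Tr(b)$, has the law of $WV_0$. Here $V_0:a\to b$ is an isometry in a tracial category $\widetilde\D\supset\D$, and $W$ is a Haar unitary endomorphism of $b$ that is free from $\End_{\widetilde\D}(b)$. When $\Tr(a)=\Tr(b)$, we speak of a \textbf{free unitary}.
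\end{itemize}
A family is \textbf{independent} over $\D$ if each member has its prescribed type over the category generated by $\D$ and the other members.
\end{definition}

An isometry $V_0$ exists by (F5): take the polar part of a Gaussian in a W*-completion. The law of $WV_0$ does not depend on the choice. Indeed, two choices $V_0,V_0'$ can be placed in one W*-complete extension by amalgamating over $\D$. There $V_0'=ZV_0$ for a unitary $Z$, and $WZ$ is again a Haar unitary free from that extension.

Independent families with prescribed types and endpoints exist, by using a separate free algebra for each member. Their joint law is unique, because it can be computed by adjoining one member at a time. Consequently, successively adjoining morphisms between objects of $\D$ always produces an independent family. We ignore nonzero scalar factors that depend only on ratios of weights.

\begin{lemma}\label{lemma::moves}
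The following changes of generators, and their inverses, preserve independence and the generated category.
\begin{enumerate}
\item A loop may be conjugated by a unitary of $\D$. A Gaussian or a Haar isometry may be composed on either side with unitaries of $\D$.
\item A loop at $a\oplus b$ may be replaced by loops at $a$ and $b$ and a Gaussian $a\to b$. A Gaussian $a\to a$ may be replaced by two loops at $a$.
\item If $\Tr(a)<\Tr(b)$, a Gaussian $a\to b$ may be replaced by a Haar isometry $a\to b$ and a loop at $a$. After W*-completion, this also holds for equal weights.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(4)] If $U:a\oplus a'\to b$ is a free unitary, then $V=U|_a$ is a Haar isometry over $\D$, and $U|_{a'}$ is a free unitary over $\D[V]$ from $a'$ to the object $1-VV^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may include the untouched generators in $\D$. The inverse changes are justified by the uniqueness of joint laws.

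Statement (1) is immediate from the definitions. For (2), take the three corners of the loop, respectively the real and imaginary parts of the Gaussian. They are jointly $\D$-valued semicircular, and the formula $\E(sfs)=\tr(f)1$ shows that their mixed covariances vanish. Now apply (F4).

For (3), let $X_0=V_0|X_0|$ be a Gaussian $a\to b$, and freely adjoin Haar unitaries $W$ at $b$ and $W'$ at $a$. By (1), $X=WX_0W'$ is a Gaussian over $\D$. Its modulus $W'^*|X_0|W'$ is free from $\End_\D(a)$. By (F5), a homeomorphism of its spectrum turns it into a loop. The polar part $W(V_0W')$ is a Haar isometry over the W*-completion of $\D[X_0,W']$, which contains $|X|$. If $\Tr(a)<\Tr(b)$, then $|X|$ is invertible, so the polar part lies in $\D[X]$.

For (4), model $U$ as $WU_0(1_a\oplus W')$, where $U_0$ is a unitary of $\widetilde\D$ and $W,W'$ are freely adjoined Haar unitaries at $b,a'$. Then $V=WU_0|_a$ lies in $\widetilde\D[W]$. Also $U|_{a'}=(U_1W'U_1^*)U_1$, where $U_1=WU_0|_{a'}$ is a unitary of $\widetilde\D[W]$ from $a'$ to $1-VV^*$.
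\end{proof}

A free unitary $U:P\to Q$ can also be modelled as $WU_0W'^*$, with Haar unitaries adjoined at both ends. A word in $U$, $U^*$ and $\D$ then becomes a reduced word in $W$ and $W'$, provided $f$ is centered in each subword $UfU^*$ or $U^*fU$. Hence
\begin{equation}\label{eqn::HNN}
\End_{\D[U]}(P\oplus Q\oplus r)=\End_\D(P\oplus Q\oplus r)*_{\C^3}\big(M_2(\C)\oplus\C\big),
\end{equation}
with $U$ an off-diagonal matrix unit.

\subsection{Enlarging a tracial module}

\begin{lemma}\label{lemma::equivariant}
Let $\D$ be a tracial module, $a$ a nonzero object, and $E$ a unital C*-algebra with a faithful tracial state. Form the free extension by one copy $\{e_c:e\in E\}$ of $E$ at $ac$ for each $c\in\Irr$. The module structure of $\D$ extends uniquely to a tracial module structure with $e_1\otimes c=e_c$.
\end{lemma}

\begin{proof}
For $y\in\cat$, choose isometries $w_j:c_j\to y$ with $c_j\in\Irr$ and $\sum_jw_jw_j^*=1$. Put $e_y=\sum_j(1_a\otimes w_j)e_{c_j}(1_a\otimes w_j^*)$. This does not depend on the choices, is natural in $y$, and is a $*$-homomorphism in $e$. We are forced to define $e_c\otimes y=e_{cy}$. By naturality, this gives an action of $\cat$ on the algebraic free extension.

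Suppose that $f:ac'\to ac$ in $\D$ is orthogonal to $1_a\otimes\cat(c'\to c)$. For $g\in\cat(cy\to c'y)$, Equation \eqref{eqn::module} gives
$$\Tr\big((1_a\otimes g)(f\otimes y)\big)=\Tr\big((1_a\otimes\ptr_yg)f\big)=0.$$
So $f\otimes y$ has the same orthogonality property. For $c,c'\in\Irr$, this property is exactly the condition on an interior letter of a reduced word. Decomposing $cy$ and $c'y$ into simple objects, we see that $-\otimes y$ takes reduced words to sums of reduced words. It therefore commutes with $\E$ and multiplies traces by $d(y)$, so it extends to the completion. Applying $\E$ reduces \eqref{eqn::module} to the same identity in $\D$.
\end{proof}

We write $\D\gen{X_i}$ for the tracial module generated by $\D$ and morphisms $X_i$ of prescribed types, such that $(X_i\otimes c)_{i,\,c\in\Irr}$ is independent over $\D$ and $X_i\otimes c$ has the same type as $X_i$. It exists by Lemma \ref{lemma::equivariant}, applied in the case of Haar isometries to a W*-complete module containing the auxiliary isometries $V_0$. It is unique, since the $X_i\otimes c$ generate it as a category over $\D$.

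The formulas in Lemma \ref{lemma::moves} commute with $-\otimes c$, because this functor preserves ratios of weights. Applying that lemma once for each $c\in\Irr$, we conclude that \textbf{all four of its statements hold for modules}.

Let $\D^\infty$ be the module obtained from $\D$ by adjoining a sequence of loops at $m$. The next lemma is a familiar swindle for semicircular families; compare \cite{PS03}.

\begin{lemma}\label{lemma::swindle}
If $\D$ is connected and $(X_i)$ is a countable family of loops and Gaussians between objects of $\D$, then $\D\gen{X_i}^\infty\cong\D^\infty$ over $\D$.
\end{lemma}

\begin{proof}
Allot infinitely many of the loops at $m$ to each $X_i$. Given $a$ and $b$, embed $a\oplus b$ into $m^{\oplus n}$. By Lemma \ref{lemma::moves}(2), $n^2$ loops at $m$ can be replaced by one loop at $m^{\oplus n}$. By (1) and (2), infinitely many of these can be replaced by a family containing infinitely many loops at $a$ and infinitely many Gaussians $a\to b$. One more generator of either kind is absorbed by relabelling.
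\end{proof}

\subsection{Concrete bimodules}

\begin{proposition}\label{prop::realization}
Let $\D$ be a connected tracial module of the form $\D_1^\infty$. Then $B=\End(m)$ is simple, has a unique trace and has stable rank one, and objects of $\D$ satisfy cancellation. The spaces $\ff(c)=\D(m\to mc)$ form a realization of $\cat$ over $B$. Two such realizations are equivalent if and only if there is a unitary equivalence of modules that preserves $m$ up to isomorphism.
\end{proposition}

\begin{proof}
The C*-algebra of one of the loops is a free factor of $B$, and the complementary factor contains another loop. So (F1) applies. By connectedness, $a\mapsto\D(m\to a)$ identifies $\D$ with the category of finitely generated projective right $B$-modules. This gives cancellation.

For $\xi,\eta\in\ff(c)$ and $b,b'\in B$, set
$$b\rhd\xi\lhd b'=(b\otimes c)\xi b',\qquad\langle\xi|\eta\rangle_B=\xi^*\eta,\qquad{}_B\langle\xi,\eta\rangle=\ptr_c(\xi\eta^*).$$
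Morphisms of $\cat$ act by composition. Compatibility with the trace is \eqref{eqn::module}. An embedding $mc\to m^{\oplus n}$ gives $\xi_i\in\ff(c)$ with $\sum_i\xi_i\xi_i^*=1$. They form a right basis, and $\sum_i{}_B\langle(1\otimes g)\xi_i,\xi_i\rangle$ is the categorical trace of $g\in\End(c)$. The rotation
$$\xi^\sharp=(\xi^*\otimes\overline c)(1_m\otimes\mathrm{coev}_c)$$
exchanges the two actions and the two inner products. It identifies $\overline{\ff(c)}$ with $\ff(\overline c)$, and so supplies a left basis satisfying the corresponding trace formula.

For every object $a$, the map
\begin{equation}\label{eqn::tensorator}
\D(m\to a)\boxtimes_B\ff(c)\longrightarrow\D(m\to ac),\qquad\xi\boxtimes\eta\longmapsto(\xi\otimes c)\eta,
\end{equation}
is isometric. It is onto, since $\zeta=\sum_i(\xi_i\otimes c)(\xi_i^*\otimes c)\zeta$ whenever $\sum_i\xi_i\xi_i^*=1_a$. For $a=mc'$ these maps form an associative tensorator. By the zig-zag equations, the rotations make $\ff$ bi-involutive.

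To prove fullness, let $c,c'\in\Irr$. A bimodule map is a morphism $T:mc\to mc'$ with $T(b\otimes c)=(b\otimes c')T$ for all $b\in B$. If $c=c'$, subtract a scalar to make $T$ centered. We must show that $T=0$. Approximate $T$ by a morphism $T_0$, centered if $c=c'$, that does not involve the orbit of one of the loops $t$. For a Haar unitary $y\in C^*(t)$, the word $T_0^*(y\otimes c')T_0(y^*\otimes c)$ is reduced, so it has trace zero. With $T$ in place of $T_0$, its trace is $\Tr(T^*T)$. Hence $T=0$. Faithfulness is clear. The two trace formulas now say that $\ff(c)$ is normalized and minimal.

Finally, $\ff$ is defined in terms of the pair $(\D,m)$, and \eqref{eqn::tensorator} recovers this pair from $\ff$.
\end{proof}

\section{Classifying free realizations}\label{sec::classifying}

\subsection{Presentations and their K-theory}

\begin{definition}\label{dfn::free}
A \textbf{presentation} $\cP$ consists of the following data.
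\begin{itemize}
\item A countable set $I$ of \textbf{generators} with weights $\mu(i)>0$, including a distinguished generator $m$ of weight $1$. Let $\A$ be the direct sum of regular modules generated by objects $i\in I$ of these weights.
\item A countable set $J$ of \textbf{relations}, each a pair $(P_j,Q_j)$ of nonzero objects of $\A$ of equal weight.
\end{itemize}
The module $\Fr(\cP)$ is obtained from $\A$ by adjoining a sequence of loops at one object in each nonzero isomorphism class, and a free unitary $U_j:P_j\to Q_j$ for each $j\in J$. The associated functor $\ff$ is the \textbf{free realization} of $\cP$. Its weighted complex $C(\cP)$ is
$$\partial:R^{(J)}\longrightarrow R^{(I)}=K_0(\A),\qquad\partial j=[P_j]-[Q_j],$$
with the weight induced by $\mu$ and base point $[m]$.
\end{definition}

For $a\in\A$ and $n>\Tr(a)$, the module $\Fr(\cP)$ contains a Gaussian $a\to m^{\oplus n}$, and hence its polar part. So it is connected. Relabelling loops gives $\Fr(\cP)\cong\Fr(\cP)^\infty$, and Proposition \ref{prop::realization} applies. The algebra $\End(m)$ is separable. It is exact by (F2), \eqref{eqn::amalgam}, \eqref{eqn::HNN} and passage to inductive limits.

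\begin{proposition}\label{prop::K}
Let $\D=\Fr(\cP)$. Then $K_1(\A,\D)=0$, and the complex $K_0(\A,\D)\to K_0(\A)$ of $R$-modules is $C(\cP)$. In particular, $K_i(\D)=H_i(C(\cP))$ for $i=0,1$.
\end{proposition}

\begin{proof}
Forget the action and adjoin the generators one at a time. By \eqref{eqn::amalgam} and (F3), a loop contributes no relative K-theory, since $\C\subset C([-2,2])$ is a homotopy equivalence. The inclusion $\C^3\subset M_2(\C)\oplus\C$ has relative groups $\Z$ and $0$, the former generated by the off-diagonal matrix unit. So by \eqref{eqn::HNN} and (F3), a free unitary $U:P\to Q$ contributes $\Z[P,Q,U]$ in degree zero and nothing in degree one.

The exact sequence of a triple and continuity now give $K_1(\A,\D)=0$, and show that $K_0(\A,\D)$ is free abelian on the classes $[P_jc,Q_jc,U_j\otimes c]$ for $j\in J$ and $c\in\Irr$. This is $R^{(J)}$. The last assertion follows from \eqref{eqn::relative} and $K_1(\A)=0$.
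\end{proof}

\subsection{Tietze transformations}

\begin{lemma}\label{lemma::generators}
Let $\cP^+$ be obtained from $\cP$ by adding countably many generators $b$, and one relation $(N_b\oplus b,P_b)$ for each of them, where $N_b,P_b$ are nonzero objects of $\A$. Then there is an equivalence $\Fr(\cP)\simeq\Fr(\cP^+)$ that preserves the old generators.
\end{lemma}

\begin{proof}
Put $\D=\Fr(\cP)$, and let $\A'$ be the sum of the new regular modules. Then $\Fr(\cP^+)$ is obtained from $(\D\oplus\A')\gen{U_b}$ by adjoining loops. The restrictions $V_b=U_b|_{N_b}$ are independent Haar isometries over $\D$.

The unitary $U_b|_b$ identifies $b$ with the object $q_b=1-V_bV_b^*$, and carries $1_b\otimes g$ to $1_{q_b}\otimes g$ for every morphism $g$ of $\cat$. The module $\A'$ has no other morphisms. Hence the inclusion $\D\gen{V_b}\subset(\D\oplus\A')\gen{U_b}$ is an equivalence.

Let $s_b$ be loops at $N_b$, and let $X_b:N_b\to P_b$ be Gaussians. Lemmas \ref{lemma::swindle} and \ref{lemma::moves}(3) give
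$$\Fr(\cP^+)\simeq\D\gen{V_b}^\infty\cong\D\gen{V_b,s_b}^\infty\cong\D\gen{X_b}^\infty\cong\D^\infty\cong\D.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma::relations}
Let $\D=\Fr(\cP)$, and let $(P,Q)$ and $(P',Q')$ be two further relations with $[P]-[Q]=[P']-[Q']$ in $K_0(\D)$. For free unitaries $U:P\to Q$ and $U':P'\to Q'$, we have $\D\gen{U}^\infty\cong\D\gen{U'}^\infty$ over $\D$. The same holds for countably many such pairs simultaneously.
\end{lemma}

\begin{proof}
First suppose that $P'=N\oplus P$ and $Q'=N\oplus Q$ with $N\neq0$. By Lemma \ref{lemma::moves}(4), adjoining $U'$ amounts to adjoining a Haar isometry $V:N\to N\oplus Q$, and then a free unitary $U_1$ from $P$ to $q=1-VV^*$.

In $\D\gen{V}^\infty$ we have $N\oplus q\cong N\oplus Q$. By cancellation, this module contains a unitary $Z:q\to Q$. Then $U=ZU_1$ is a free unitary over $\D\gen{V}^\infty$, and its endpoints lie in $\D$. We may therefore adjoin it first. With a loop $s$ at $N$ and a Gaussian $X:N\to N\oplus Q$, we obtain
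$$\D\gen{U'}^\infty\cong\D\gen{U,V}^\infty\cong\D\gen{U,V,s}^\infty\cong\D\gen{U,X}^\infty\cong\D\gen{U}^\infty.$$

In general, replace the two relations by $(Q'\oplus P,Q'\oplus Q)$ and $(Q\oplus P',Q\oplus Q')$. By cancellation, these have isomorphic sources and isomorphic targets in $\D$, so Lemma \ref{lemma::moves}(1) applies. For countably many pairs, allot a separate sequence of loops to each. The changes of generators then involve disjoint subfamilies.
\end{proof}

\begin{lemma}\label{lemma::basis}
Suppose that $\cP$ and $\cP'$ have the same weighted generators, and that $\partial'g=\partial$ for some isomorphism $g:R^{(J)}\to R^{(J')}$. Then there is an equivalence $\Fr(\cP)\simeq\Fr(\cP')$ that preserves the generators.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma::relations}, the module of a presentation depends on its relations only through the classes $\partial j$. Two changes of basis in degree one leave it unchanged.
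\begin{itemize}
\item We may change the signs of any basis vectors, by replacing $U_j$ with $U_j^*$.
\item Given a partition $J_1\sqcup J_2$ of the basis, we may add an element of the span of $J_2$ to each member of $J_1$. This is Lemma \ref{lemma::relations} for the presentation with relations $J_2$.
\end{itemize}
The map $(x,y)\mapsto(y,-x)$ is a product of three block elementary matrices. So if two disjoint parts of the basis span two copies of the same module, we may exchange the bases of these copies.

Use $g$ to regard $J$ and $J'$ as bases of one module $M$. By Lemma \ref{lemma::generators}, we may add generators $b$ of weight $1$ with relations $(m\oplus b,m\oplus m)$, indexed by $J'\sqcup J\sqcup J'\sqcup\cdots$. The degree-one module becomes $M\oplus M\oplus\cdots$, with bases
$$J,\ J',\ J,\ J',\ J,\ \dots$$
in positions $0,1,2,\dots$. Exchange the bases in positions $(0,1),(2,3),\dots$ all at once, and then those in positions $(1,2),(3,4),\dots$. The result is $J',J',J,J',J,\dots$. This is $\cP'$ with the same added generators and relations, and Lemma \ref{lemma::generators} removes them.
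\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::A}]
Statement (1) was proved above.

For (2), suppose that $C(\cP)$ and $C(\cP')$ are homotopy equivalent, and identify their modules $H_0$ accordingly. Represent the class of each generator $b\in I'$ as $[P_b]-[N_b]$, with nonzero $P_b,N_b\in\A$, and enlarge $\cP$ as in Lemma \ref{lemma::generators}. Enlarge $\cP'$ by the generators in $I$ in the same way. Neither the modules nor the homotopy types change.

Both complexes now have $R^{(I\sqcup I')}$ in degree zero, with the same map to $H_0$. Let $(g_0,g_1)$ be a homotopy equivalence between them that induces the identity on $H_0$. By projectivity, $g_0-1=\partial'h$ for some $h$. The chain map $(1,g_1-h\partial)$ is homotopic to $(g_0,g_1)$, so $g_1-h\partial$ is an isomorphism by the five lemma. Lemma \ref{lemma::basis} gives an equivalence of modules. The two distinguished objects have the same class in $K_0$, so they are isomorphic by cancellation. Proposition \ref{prop::realization} shows that the realizations are equivalent.

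Conversely, an equivalence of realizations gives an equivalence of modules $\Fr(\cP)\simeq\Fr(\cP')=:\D$. It preserves $m$, and it preserves the trace by uniqueness. Consider the resulting functor $\A\oplus\A'\to\D$. By Proposition \ref{prop::K}, both $C(\cP)$ and $C(\cP')$ map to the complex
$$K_0(\A\oplus\A',\D)\longrightarrow K_0(\A\oplus\A').$$
By \eqref{eqn::relative}, both maps induce the identity of $K_*(\D)$ on homology. Quasi-isomorphic bounded complexes of free modules are homotopy equivalent, and the equivalence obtained here preserves the weight and the base point.

For (3), start with a weighted complex. Add a generator $m$, and a relation identifying it with a lift of the base point. Add a large multiple of $m$ to each old basis vector in degree zero, so that all weights become positive. Each $\partial j$ is then a difference of two nonzero objects of $\A$. Their weights agree because $\mu\partial=0$.
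\end{proof}

\section{Identifying the GJS realization}\label{sec::absorbing}

A GJS module may be generated by a single orbit, so it has no spare loops to which Lemma \ref{lemma::swindle} could apply. The following theorem provides them.

\begin{theorem}\label{thm::absorption}
Let $\D=\D_0\gen{X}$, where $X:m\to b$ is a Gaussian or a free unitary. Suppose that $\End_\D(m)$ contains Haar unitaries $u$ and $v$ such that
\begin{itemize}
\item $u$ lies in the unital C*-algebra generated by $X^*\End_{\D_0}(b)X$;
\item $v$ lies in the submodule generated by $\D_0$ and $XX^*$.
\end{itemize}
Then $\D\cong\D^\infty$ over $\D_0$.
\end{theorem}

\subsection{Three estimates}

Let $G$ be the free group on $u,v$, and let $\tau$ be its canonical trace. Define $\lambda:G\to\Z[G]$ by
$$\lambda(u)=1-u,\qquad\lambda(v)=0,\qquad\lambda(gg')=\lambda(g)+g\lambda(g').$$
The first lemma is our version of the small cocycle lemma of \cite{OAI26}.

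\begin{lemma}\label{lemma::word}
For every $\eta>0$ and $n\geq1$, there are $w\in G\setminus\{1\}$ and $h\in\R[G]$ such that
$$\|h\|_2<\eta,\qquad\|\lambda(w)h-(1-w)\|_2<\eta,\qquad\tau\big(h\lambda(w^j)\big)=\tau(1-w^j)\quad\text{for }|j|\leq n.$$
\end{lemma}

\begin{proof}
For $N\geq3$, define distinct positive integers $n_1,\dots,n_N$ by $n_1+\dots+n_k=N^k$. Put
$$g_k=v^{n_1}uv^{n_2}\cdots uv^{n_k},\qquad w=g_Nu,\qquad T=N^{-1/2}\sum_{k=1}^Ng_k.$$
Then $\lambda(w)=N^{1/2}T(1-u)$.

We claim that, as $N\to\infty$, the moments of $TT^*$ converge to those of the free Poisson law $\nu$ of rate one. Suppose that $N>r$ and $g_{k_1}g_{k_2}^{-1}\cdots g_{k_{2r-1}}g_{k_{2r}}^{-1}=1$. Counting exponents of $v$ in base $N$, we see that the indices in odd and even positions form the same multiset. The tuples of this kind that contain two consecutive integers number $O(N^{r-1})$.

For any other such tuple, list its distinct indices as $l_1<l_2<\cdots$. The elements $y_j=g_{l_j}^{-1}g_{l_{j+1}}$ are positive words of the form $uv^{a_j}u\cdots v^{b_j}$, where the $a_j$ are distinct and the $b_j$ are distinct. In a reduced product of the $y_j^{\pm1}$, the second displayed letter $u$ of each factor survives. So the $y_j$ are free, and our product equals $1$ exactly when it would do so for free generators $g_k$. The claim now follows from the free central limit theorem.

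Fix $\varepsilon>0$. Since $\nu$ has compact support and no atom at $0$, there is a real polynomial $\varphi$ with $\|x\varphi(x)-1\|_{L^2(\nu)}<\varepsilon/2$. Put $a=L^{-1}\sum_{j=0}^{L-1}u^j$, and write $1-a=(1-u)f(u)$ with $f$ a real polynomial. For $h_1=N^{-1/2}f(u)T^*\varphi(TT^*)$, H\"older's inequality gives
$$\|\lambda(w)h_1-1\|_2\leq\|TT^*\varphi(TT^*)-1\|_2+\|T\|_6\,\|a\|_6\,\|T^*\varphi(TT^*)\|_6.$$
The two $6$-norms involving $T$ are bounded in $N$, and $\|a\|_6\to0$ as $L\to\infty$. Choosing first $L$ and then $N$, we obtain $\|\lambda(w)h_1-1\|_2<\varepsilon$ and $\|h_1\|_2<\varepsilon$.

Finally, set $h=h_1\sum_{|i|\leq n}\alpha_iw^{-i}$, and impose
$$\tau\big(w^j\lambda(w)h\big)=\tau\big(w^j(1-w)\big)\qquad\text{for }|j|\leq n.$$
This is a real linear system for $\alpha$ whose matrix is entrywise within $\varepsilon$ of the identity. For small $\varepsilon$ it has a solution, which tends to the coefficient vector of $1-w$ as $\varepsilon\to0$. This gives the two inequalities. The equalities follow from $\lambda(w^{j+1})-\lambda(w^j)=w^j\lambda(w)$.
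\end{proof}

In a tracial free product $D*E$, call a product an \textbf{$E$-word} if it alternates between centered elements of $E$ and $D$, and begins and ends in $E$. For $E$-words $Y,Z$ and $x,y\in D$, freeness and traciality give
\begin{equation}\label{eqn::words}
\tau(xY)=0,\qquad\tau(xYyZ)=\tau(x)\tau(y)\tau(YZ).
\end{equation}
When $G\subset U(D)$, we write $k\cdot H=\sum_gk(g)gHg^{-1}$ for $k\in\C[G]$.

\begin{lemma}\label{lemma::norm}
Suppose that $G\subset U(D)$ and that $\tau$ vanishes on $G\setminus\{1\}$. For every $E$-word $Y$ and all $g_1,g_2\in G$, we have $\|k\cdot(g_1Yg_2)\|\leq2\|Y\|\,\|k\|_2$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of $L^2(D*E)$ onto the span of the alternating centered words that begin in $E$. Then $(1-\Pi)Y(1-\Pi)=0$, and the projections $g\Pi g^{-1}$, for $g\in G$, are mutually orthogonal. Write $Y=\Pi Y+(1-\Pi)Y\Pi$. The summands coming from the first term have orthogonal ranges. The adjoints of those coming from the second term also have orthogonal ranges. So each of the two sums has norm at most $\|Y\|\,\|k\|_2$.
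\end{proof}

\begin{lemma}\label{lemma::rotation}
Let $w$ be a Haar unitary free from a standard semicircular element $t$, and let $z\in C^*(w)$ be standard semicircular. For every $\varepsilon>0$, there are skew-adjoint polynomials $K_1,\dots,K_r$ in $w^{\pm1}$ and $t$ such that $\|\Ad(e^{K_1}\cdots e^{K_r})(t)-z\|<\varepsilon$.
\end{lemma}

\begin{proof}
Put $S=C^*(t,z)$. The closure of $[S,t]$ contains $[S,f(t)]$ for every continuous $f$. For a Haar unitary $y\in C^*(t)$, it therefore contains $z-y^kzy^{-k}=[y^{-k},y^kz]$. The elements $y^kzy^{-k}$ are free semicirculars, so their averages tend to zero in norm. Hence $\|[K,t]-z\|<\varepsilon/2$ for some $K\in S$, which we may replace by its skew-adjoint part.

Let $\rho_\theta$ be the rotation automorphisms of $S$, with $\rho_\theta(t)=t\cos\theta+z\sin\theta$. Solve $U_\theta'=\rho_\theta(K)U_\theta$ with $U_0=1$. The derivative of $U_\theta^*\rho_\theta(t)U_\theta$ is $U_\theta^*\rho_\theta(z-[K,t])U_\theta$. So $\|U_{\pi/2}tU_{\pi/2}^*-z\|<\varepsilon$. The unitary $U_{\pi/2}$ is a finite product of exponentials of skew-adjoint elements, and we approximate these elements by polynomials.
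\end{proof}

\subsection{Equivariant flows}

\begin{proof}[Proof of Theorem \ref{thm::absorption}]
Let $t$ be one new loop at $m$. For $c\in\Irr$, write $X_c,u_c,v_c,t_c$ for the images of $X,u,v,t$ under $-\otimes c$.

\medskip
\emph{Step 1: an integration by parts formula.} Let $\mathfrak P$ be the algebraic $*$-category freely generated by $\D_0$, symbols $X_c$, unitary symbols $u_c,v_c$, and self-adjoint symbols $t_c$. Pull back the trace along the evaluation map to $\D\gen{t}$.

Fix $c$. The endomorphism algebra of $mc$ in $\mathfrak P$ is an algebraic free product $D*E$, where $E=\C[t_c]$ and $D$ is spanned by the words without $t_c$. Its normalized trace $\tau$ is the free product trace. For $H\in D*E$, define a derivation $\delta_H$ of $\mathfrak P$ by
$$\delta_HX_c=-X_cH,\qquad\delta_HX_c^*=HX_c^*,\qquad\delta_Hu_c=[H,u_c],$$
letting it vanish on $\D_0$ and the remaining symbols. There is a derivation $\nabla:D\to D\otimes D$, independent of $H$, such that $\delta_Hx=\sum x'Hx''$ whenever $\nabla x=\sum x'\otimes x''$.

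Let $y\in C^*(t_c)$ be a unitary. By Lemma \ref{lemma::moves}(1), replacing the single generator $X_c$ by $X_cy^*$ preserves all traces. By hypothesis, this substitution sends $u_c$ to $yu_cy^*$, fixes $u_{c'}$ for $c'\neq c$, and fixes every $v_{c'}$. We draw two conclusions.

First, taking $y$ to be a Haar unitary shows that $u_c$ and $v_c$ are free. We identify the group they generate with $G$. Then
$$\delta_Hg=(\lambda(g)\cdot H)g,\qquad\nabla g=\sum_{k\in G}\lambda(g)(k)\;k\otimes k^{-1}g.$$
Second, take $y=e^{i\theta t_c}$ and differentiate the trace of $t_cx$ at $\theta=0$. This gives $(\tau\otimes\tau)(\nabla x)=0$ for all $x\in D$.

Apply the last identity to $g_1xg_2$, with $g_1,g_2\in G$. In the Leibniz rule, the term containing $\nabla g_1$ is $\tau(\lambda(g_1))\tau(xg_2g_1)$, and the term containing $\nabla g_2$ is $-\tau(\lambda(g_2^{-1}))\tau(xg_2g_1)$. Therefore
\begin{equation}\label{eqn::parts}
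\sum\tau(x'g_1)\,\tau(g_2x'')=\tau\big(\lambda(g_2^{-1})-\lambda(g_1)\big)\,\tau(xg_2g_1).
\end{equation}

\medskip
\emph{Step 2: a trace-preserving derivation.} Let $K$ be a skew-adjoint polynomial in an abstract Haar unitary $w$ and in $t$. Write $K=K'+K''$, where $K'$ is a Laurent polynomial in $w$, and $K''$ is a finite sum of terms $w^pYw^q$ with $Y$ an $E$-word. Both parts are skew-adjoint. Let $n\geq1$ bound all the numbers $|p|$ and $|q|$.

Given $\eta>0$, choose $w\in G$ and $h$ by Lemma \ref{lemma::word}. Evaluate these expressions at $u_c,v_c,t_c$, and put $H=h\cdot K''$. Let $\delta^{(c)}$ be the $*$-derivation that agrees with $\delta_H$ on all generators except $t_c$, and satisfies $\delta^{(c)}t_c=[K,t_c]$. We claim that $\Tr\circ\delta^{(c)}=0$.

This functional vanishes on commutators. A word involving a symbol with index $c$ can be rotated to an endomorphism of $mc$, so it suffices to work in $D*E$. The contribution of $K'$ is zero, because conjugating $t_c$ by $e^{\theta K'}$ preserves all traces. So assume $K=K''$.

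Inner derivations are killed by $\tau$, so we may consider $\Delta=\delta^{(c)}-[K,\cdot\,]$, which vanishes on $E$. By \eqref{eqn::words}, $\tau\circ\Delta$ vanishes on $D$. Modulo commutators, it remains to treat the words $x_1e_1\cdots x_re_r$ with centered letters $x_i\in D$ and $e_i\in E$.

Consider the contribution of one letter $x=x_i$ and one term $w^pYw^q$ of $K$. Let $Z$ be the $E$-word formed by the other letters in cyclic order. By \eqref{eqn::words} and \eqref{eqn::parts}, the derivation $\delta_H$ contributes $\tau(YZ)$ times
\begin{align*}
\sum_gh(g)\sum\tau(x'gw^p)\,\tau(w^qg^{-1}x'')&=\tau\big(h(\lambda(w^{-q})-\lambda(w^p))\big)\,\tau(xw^{p+q})\\
&=\big(\tau(w^p)-\tau(w^q)\big)\,\tau(xw^{p+q}).
\end{align*}
The inner derivation contributes $\tau(YZ)$ times $\tau(w^p)\tau(w^qx)-\tau(xw^p)\tau(w^q)$. This is the same number, which proves the claim.

Hence $\delta=\sum_c\delta^{(c)}$, a finite sum on each word, satisfies $\Tr\circ\delta=0$.

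\medskip
\emph{Step 3: the flow.} Regard $H$ and $K$ as polynomials in $u^{\pm1},v^{\pm1},t$. In $\End_{\D\gen{t}}(m)$, solve
$$U_1'=H(u_\theta,v,t_\theta)U_1,\qquad U_2'=K(u_\theta,v,t_\theta)U_2,\qquad U_1(0)=U_2(0)=1,$$
where $u_\theta=U_1uU_1^*$ and $t_\theta=U_2tU_2^*$. This equation is polynomial with skew-adjoint coefficients. Its solutions are therefore unitary, global and real analytic. Put $X_\theta=XU_1^*$.

For an endomorphism $f$ in $\mathfrak P$, let $f_\theta$ be its value at the translates of $X_\theta,u_\theta,v,t_\theta$. Then $\frac{d}{d\theta}f_\theta=(\delta f)_\theta$. By Step 2, all derivatives of the analytic function $\Tr(f_\theta)$ vanish at $0$, so this function is constant. The substitution thus extends to a trace-preserving functor $\beta_\theta$ on $\D\gen{t}$ that fixes $\D_0$. It commutes with the action of $\cat$, since it does so on generators. Uniqueness of solutions gives $\beta_\theta\beta_{\theta'}=\beta_{\theta+\theta'}$, so $\beta_\theta$ is an automorphism.

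Lemma \ref{lemma::norm} gives a constant $C$, depending only on the abstract polynomial $K$, such that
$$\|H\|\leq C\eta,\qquad\|\delta w-[K,w]\|=\big\|\big(\lambda(w)h-(1-w)\big)\cdot K''\big\|\leq C\eta.$$
Since $\beta_\theta$ is isometric, $\|\beta_1X-X\|\leq C\eta\|X\|$. Moreover, the pair $(\beta_\theta w,\beta_\theta t)$ solves the equations $w'=[K(w,t),w]$ and $t'=[K(w,t),t]$ up to an error $C\eta$. The exact solution is given by $\Ad e^{\theta K}$. By Gr\"onwall's inequality, $\beta_1$ and $\Ad e^K$ differ by $O(\eta)$ on $w$ and $t$, with a constant that again depends only on $K$. So as $\eta\to0$, their difference tends to zero on each fixed element of the abstract algebra $C^*(w)*C^*(t)$.

\medskip
\emph{Step 4: absorbing the loops.} Apply Step 3 to the polynomials $K_1,\dots,K_r$ of Lemma \ref{lemma::rotation}, with the same $w$ and $h$ for all of them, and compose the resulting automorphisms. For every $\varepsilon>0$, we obtain an automorphism $\beta$ of $\D\gen{t}$ over $\D_0$ and an element $z\in C^*(u,v)$ with
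$$\|\beta X-X\|<\varepsilon,\qquad\|\beta t-z\|<\varepsilon.$$

Now let $t^{(1)},t^{(2)},\dots$ be the loops of $\D^\infty$. We can apply this statement to $t^{(i)}$, including the other loops in $\D_0$. Do so for $i=1,\dots,k$ in turn, each time with an error so small that the earlier elements $z$ are nearly fixed. Polynomials in the generators are dense. Hence, for finite sets of morphisms $F$ in $\D$ and $F'$ in $\D^\infty$ between objects of $\D_0$, some automorphism of $\D^\infty$ over $\D_0$ moves $F$ by less than $\varepsilon$ and takes $F'$ to within $\varepsilon$ of $\D$.

We finish with a one-sided intertwining. Put $\alpha_0=\mathrm{id}$ and $\alpha_k=\alpha_{k-1}\gamma_k^{-1}$, where $\gamma_k$ is such an automorphism for $\varepsilon=2^{-k}$ and $F'=\alpha_{k-1}^{-1}\{X,t^{(1)},\dots,t^{(k)}\}$. Each of $X,t^{(1)},\dots,t^{(k)}$ then lies within $2^{-k}$ of $\alpha_k(f)$ for some $f$ in $\D$. At every stage, let $F$ contain $X$ and all morphisms $f$ chosen earlier. The restrictions $\alpha_k|_\D$ converge pointwise to a trace-preserving module functor $\D\to\D^\infty$. Its range is closed and contains $\D_0$, $X$ and every $t^{(i)}$, so it is an isomorphism.
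\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::B}]
We first express the GJS construction for $x=\sigma\oplus\overline\sigma$ in our terms. The corners ${}_lB_r$ of the algebra $B_\infty$ in \cite[Section 3]{HHP20} are the morphism spaces of a tracial module. It contains the regular module, and $\cat$ acts by adding through strings. Under the identification ${}_0B_n\cong{}_nB_0$ given there, the GJS realization is the functor $c\mapsto\D(m\to mc)$, with $m=1$.

Let $X:1\to\sigma$ be the diagram consisting of a single $\sigma$-string ending on the bottom boundary. By Frobenius reciprocity, $\cat$ and the $X_c$ generate the module. The $X_c$ and their adjoints are linear combinations of operator-valued semicircular elements. Joining the two bottom strings gives $\E(X_cfX_{c'})=0$ and
$$\E(X_c^*fX_{c'})=\delta_{c,c'}\frac{\Tr(f)}{d(c)}1,\qquad\E(X_cfX_{c'}^*)=\delta_{c,c'}\frac{\Tr(f)}{d(c)}1,$$
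for $c,c'\in\Irr$ and composable morphisms $f$ of $\cat$. Up to a common factor, these are the covariances of independent Gaussians. So by (F4), the GJS module is $\cat\gen{X}$. In the same way, the family $(\sigma_i)$ gives $\D=\cat\gen{X_i}$, with Gaussians $X_i:1\to\sigma_i$.

The construction is symmetric in $\sigma$ and $\overline\sigma$, so $X_1^\sharp$ is a Gaussian $1\to\overline{\sigma_1}$ over $\cat$. Since $d(\sigma_1)\geq1$, (F5) shows that
$$X_1^*X_1\qquad\text{and}\qquad\ptr_{\sigma_1}(X_1X_1^*)=(X_1^\sharp)^*X_1^\sharp$$
have atomless laws. Continuous functional calculus gives Haar unitaries $u$ and $v$ as in Theorem \ref{thm::absorption}. Thus $\D\cong\D^\infty$ over $\cat$.

In particular, $\End_\D(c)$ is simple for each $c\in\Irr$, by (F1). If $c$ is a summand of $\sigma_i$ or $\overline{\sigma_i}$, then $X_i$ or $X_i^\sharp$ gives a nonzero morphism $m\to c$. By simplicity, $c$ embeds into a multiple of $m$. Tensoring such embeddings on the right shows inductively that $\D$ is connected.

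Let $\cP_0$ be the presentation with one generator and no relations. Apply Lemma \ref{lemma::swindle} first over $\D$ and then over $\Fr(\cP_0)$, to obtain
$$\D\cong\D^\infty\cong\Fr(\cP_0)\gen{X_i}^\infty\cong\Fr(\cP_0).\qedhere$$
\end{proof}

\section{Realizing a RC*TC over a fixed C*-algebra}\label{sec::realizing}

A presentation for $\cat$ is also a presentation for $\vect$, with generators $I\times\Irr$ and relations $J\times\Irr$. By construction, the two have the same tracial category, and their complexes agree over $\Z$. A two-term complex of free abelian groups is the direct sum of $H_1$ and a free resolution of $H_0$. Theorem \ref{thm::A} for $\vect$ therefore has the following consequence.

\begin{proposition}\label{prop::forget}
The algebra $B$ of a free realization is determined by the group $H_0$, with its weight and base point, and by the rank of $H_1$. It does not otherwise depend on $\cat$. If $\mu$ identifies $H_0$ with $\Z$ and $H_1$ has rank $n\in\{2,3,\dots,\infty\}$, then $B\cong C^*_r(F_n)$.
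\end{proposition}

\begin{proof}
Only the last assertion remains. Use the presentation for $\vect$ with one generator and $n$ relations $(m,m)$. By Lemma \ref{lemma::swindle}, its module is $\vect\gen{U_j}^\infty$. Theorem \ref{thm::absorption}, with $X=U_1$, $v=U_2$ and $u=X^*vX$, identifies this with $\vect\gen{U_j}$. There $\End(m)=C^*_r(F_n)$. (For this scalar absorption, see also \cite{HiPh26,Sh26}.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::C}]
Let $B_\Lambda$ be the algebra of Proposition \ref{prop::forget} for $H_0=\Lambda$, weighted by its inclusion in $\R$, with base point $1$ and with $H_1$ of infinite rank. In particular, $B_\Z\cong C^*_r(F_\infty)$. Clearly (1) implies (2).

Assume (2), and let $(\xi_i)$ be a right basis of $\ff(c)$. The functional $b\mapsto\sum_i\tr\langle\xi_i|b\rhd\xi_i\rangle_B$ is a positive trace on $B$. By compatibility with the trace, its value at $1$ is $d(c)$, so it equals $d(c)\tr$. Thus $-\boxtimes_B\ff(c)$ multiplies the trace of every class in $K_0(B)$ by $d(c)$. This gives (3).

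Assume (3). Then $\Lambda$ is a countable $R$-module through $d$. Choose a weighted complex with $H_0=\Lambda$, and add infinitely many basis vectors in degree one on which $\partial$ vanishes. Theorem \ref{thm::A} provides a free realization of this homotopy type. By Proposition \ref{prop::forget}, its algebra is $B_\Lambda$.
\end{proof}

For example, $C^*_r(F_\infty)$ carries the Temperley--Lieb--Jones category at every integer loop value $\delta\geq2$. It also carries $\vect_\Gamma^\omega$ for every countable group $\Gamma$ and every $\omega\in H^3(\Gamma,\mathbb T)$. If $\Lambda$ is the ring of real algebraic integers, then $B_\Lambda$ carries every unitary fusion category. For fusion categories with integer dimensions, a free group of finite rank suffices.

\begin{corollary}
A unitary fusion category with $r$ simple objects is realized over $C^*_r(F_{r^2+1})$ if and only if its dimensions are integers.
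\end{corollary}

\begin{proof}
By Propositions \ref{prop::K} and \ref{prop::forget}, the trace maps $K_0(C^*_r(F_{r^2+1}))$ onto $\Z$. So the condition is necessary by Theorem \ref{thm::C}. Conversely, take one generator $m$, the relations $(mc,m^{\oplus d(c)})$ for $c\in\Irr$, and one more relation $(m,m)$. Then $H_0=\Z$, and $H_1$ has rank $r(r+1)-(r-1)=r^2+1$. Apply Proposition \ref{prop::forget}.
\end{proof}

In \cite[Section 5]{HHP20}, completing the GJS bimodules to Hilbert spaces is shown to recover the functor $\mathbb G$ of \cite{BHP12}. This completion forgets the invariant of Theorem \ref{thm::A} entirely.

\begin{corollary}
All free realizations of $\cat$ have equivalent W*-completions. Each of them recovers the functor $\mathbb G$ built from any generating family $(\sigma_i\oplus\overline{\sigma_i})$, and $\mathbb G$ does not depend on that family.
\end{corollary}

\begin{proof}
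Work with W*-completions throughout. Lemma \ref{lemma::moves}(3) now holds for equal weights. Together with Lemma \ref{lemma::swindle}, it lets us insert or delete free unitaries, so we may delete all the relations of $\cP$. The submodule $\Fr(\cP_0)$ is connected and its algebra $\End(m)$ is a $\mathrm{II}_1$ factor. It therefore has an object $P_i$ of weight $\mu(i)$ for each generator $i\neq m$. Insert free unitaries $i\to P_i$. As in Lemma \ref{lemma::generators}, the result is equivalent to $\Fr(\cP_0)$ with additional loops, and Lemma \ref{lemma::swindle} removes these. Theorem \ref{thm::B} finishes the proof.
\end{proof}

\begin{remark}
Theorem \ref{thm::A} classifies free realizations, and we do not claim that every realization over one of these algebras is free. Theorem \ref{thm::B} covers the objects $\sigma\oplus\overline\sigma$ constructed in \cite{HHP20}. It does not cover other symmetrically self-dual generators, such as a simple one. Our algebras have free group factors as their tracial completions, so the results do not address whether every RC*TC is realized over the hyperfinite $\mathrm{II}_1$ factor.
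\end{remark}

\end{document}
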